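\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\title[K\"ahler metrics with bounded scalar curvature]{On the compactness of K\"ahler metrics with bounded scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an upper bound on the scalar curvature of a compact K\"ahler manifold controls the entropy on every superlevel set of the K\"ahler potential. From this we derive a concentration-compactness theorem for K\"ahler metrics with bounded scalar curvature whose classes converge to a K\"ahler class. Along a subsequence, either the metrics converge outside a proper analytic subset, or all of their volume concentrates on countably many such subsets. No bound on the entropy, the energy or the Sobolev constant is assumed.
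\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\subsection{Background}
Fix a compact connected K\"ahler manifold $(X,\om)$ of dimension $n$, scaled so that $\int_X\om^n=1$. The K\"ahler metrics in $[\om]$ are parametrised by
\[
\cH=\{u\in C^\infty(X):\ \om_u=\om+dd^cu>0,\ \sup_Xu=0\}.
\]
For $u\in\cH$, the logarithmic volume ratio and the scalar curvature are
\[
F_u=\log\frac{\om_u^n}{\om^n},\qquad R(\om_u)=\tr_{\om_u}\big(\Ric(\om)-dd^cF_u\big),
\]
and the entropy is $\int_XF_u\,\om_u^n$.

Chen and Cheng proved in \cite{CC1,CC2} that potentials with bounded scalar curvature and bounded entropy form a precompact set in $C^{3,\alpha}$. This theorem is the analytic core of the existence theory for constant scalar curvature K\"ahler (cscK) metrics, where the entropy is controlled by coercivity of the $K$-energy. The convergence theorems for degenerating classes in \cite{Li,PT} also rest on an entropy bound. The Riemannian compactness theory \cite{TV,ZZ} needs a non-collapsing hypothesis instead.

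The entropy bound fails whenever the existence theory breaks down. This happens at the end of Chen's continuity path \cite{C3} in a class without cscK metrics, and for cscK metrics whose classes approach such a class. Donaldson's conjectural picture \cite{Do} predicts that an unstable manifold splits into pieces, some of which carry limit metrics while others collapse. This behaviour has been seen in symmetric examples; see Sz\'ekelyhidi \cite{Sz} and Tian--Zhang \cite{TZ}.

\subsection{Concentration of volume}
We are therefore led to the following problem.

\begin{q}\label{question}
How can K\"ahler metrics with bounded scalar curvature degenerate when the entropy is unbounded? Is the degeneration confined to analytic subsets?
\end{q}

Two cases are well understood. For $n=1$, this is the blow-up analysis of Brezis and Merle \cite{BM}; see also Chen \cite{C1}. For the K\"ahler--Einstein continuity path on a Fano manifold, the analytic set is given by Nadel's multiplier ideal sheaf \cite{N}; see also McCleerey--Tosatti \cite{MT}. In both cases the volume form is directly controlled by a quasi-plurisubharmonic function. For $n\ge2$, a scalar curvature bound only controls the trace of $dd^cF_u$ with respect to the unknown metric. To our knowledge, Question \ref{question} has remained open in this generality.

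We work with a condition which also covers twisted equations.

\begin{defn}
For $\Lambda>0$, let $\cH^+_\Lambda$ be the set of $u\in\cH$ with
$R(\om_u)\le\Lambda(1+\tr_{\om_u}\om)$,
and let $\cH_\Lambda$ be the set of $u\in\cH$ with
$|R(\om_u)|\le\Lambda(1+\tr_{\om_u}\om)$.
\end{defn}

\subsection{Main results}

\begin{thm}\label{thm entropy}
Suppose that $-B\om\le\Ric(\om)\le B\om$. For every $u\in\cH_\Lambda^+$ and every $k>0$,
\[
\int_{\{u\ge-k\}}\max(F_u,0)\,\om_u^n\le e^{-1}+(n+2)(\Lambda+B)k.
\]
\end{thm}

With this estimate we answer Question \ref{question}.

\begin{thm}\label{thm main}
For every $\Lambda>0$ there is $\eps_0=\eps_0(X,\om,\Lambda)>0$ with the following property. Let $\om_j$ be K\"ahler metrics on $X$ such that $[\om_j]\to[\om]$ and
\[
|R(\om_j)|\le\Lambda(1+\tr_{\om_j}\om).
\]
After passing to a subsequence, $\om_j^n$ converges weakly to a probability measure $\mu$, and exactly one of the following holds.
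\begin{enumerate}
\item \emph{Compactness.} The metrics $\om_j$ converge to a K\"ahler metric in $C^{1,\alpha}(X)$, for all $\alpha<1$.
\item \emph{Partial concentration.} There is a proper analytic subset $Z\subset X$ such that $\om_j$ converges to a K\"ahler metric on $X\setminus Z$ in $C^{1,\alpha}_{loc}(X\setminus Z)$, for all $\alpha<1$. Moreover, $\eps_0\le\mu(Z)<1$.
\item \emph{Total concentration.} The measure $\mu$ is carried by a countable union of proper analytic subsets of $X$.
\end{enumerate}
\end{thm}

In particular, the singular part of $\mu$ always lives on countably many analytic subsets. If any volume survives away from them, then the metrics themselves converge on a Zariski open set. All three alternatives occur; see Remark \ref{examples}. We do not know whether a single analytic set suffices in (3), and we make no claim about completeness of the limit in (2).

\begin{cor}\label{cor general type}
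Suppose that $K_X$ is big. Then any sequence of K\"ahler metrics with uniformly bounded scalar curvature, whose classes converge to a K\"ahler class, has a subsequence converging in $C^{1,\alpha}_{loc}$ to a K\"ahler metric on a nonempty Zariski open set.
\end{cor}

\begin{cor}\label{cor path}
Let $\om_j$ be K\"ahler metrics with $[\om_j]\to[\om]$ and
\[
R(\om_j)=c_j+s_j\tr_{\om_j}\om,
\]
where $c_j\to c$ and $s_j\to s$ are constants. Suppose that the equation $R(\om')=c+s\tr_{\om'}\om$ has no solution $\om'\in[\om]$. Along a subsequence, either the volume concentrates totally, or $\om_j$ converges smoothly outside a proper analytic subset to a solution of this equation, whose volume is less than $1$. The second case holds if $2\pi c_1(K_X)+s[\om]$ is big.
\end{cor}

Chen's path is the case $[\om_j]=[\om]$ and $s_j=(1-t_j)/t_j$. The case $s_j=0$ describes cscK metrics whose classes converge to a K\"ahler class with no cscK metric.

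\subsection{Key ingredients}
We combine local Bergman kernels with cut-off functions, as in the work of Xu and Zheng \cite{XZ} on Poincar\'e type cscK metrics. Berman and Berndtsson \cite{BB} derive the convexity of the $K$-energy from the positivity of a current, and they prove this positivity with local Bergman kernels. Xu and Zheng observed that the argument can therefore be run away from a bad set, which is then removed with cut-off functions. Yao \cite{Ya} uses a related localisation on ALE manifolds. Three difficulties arise in answering Question \ref{question}.

\begin{enumerate}
\item In \cite{XZ}, the bad set is a fixed divisor, and the derivatives of the cut-off functions tend to zero. Our bad set is the region where $u$ is very negative. It moves with $u$, and we have no control of the metric near it. We cut off by a function of the velocity of the geodesic from $u$ to $0$. Such a function is constant along the Monge--Amp\`ere foliation, so it produces no error in the convexity argument. If it is decreasing, the error it produces at the endpoint $u$ has a favourable sign. This gives Theorem \ref{thm entropy}.

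Weights of this type appear in Berndtsson's conservation law \cite{Be2} and in Inoue's convexity theorem for the $\mu$-entropy \cite{I}; compare also Lahdili \cite{La}. For $k\ge-\inf u$, Theorem \ref{thm entropy} is a standard consequence of \cite{BB}. Its content lies in the smaller values of $k$.

\item We have to pass from an integral bound to a pointwise one. Theorem \ref{thm entropy} provides a set of definite volume on which both $F_u$ and $-u$ are bounded above. We move volume out of this set by solving an auxiliary Monge--Amp\`ere equation, a device taken from \cite{CC1} and \cite{GPT}. The solution is a barrier for $F_u$ on all of $X$. After its small Lelong numbers are attenuated, the barrier stays bounded away from an analytic set. There we run weighted versions of the estimates of \cite{CC1}, in the spirit of \cite{DL,PT}.

\item When all the volume escapes, it may do so at many different depths of the potential. We cut $X$ into three layers according to the size of $u$. The top layer has small volume by construction. The middle layer is controlled by Theorem \ref{thm entropy}, and the bottom layer by the barrier.
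\end{enumerate}

Section \ref{sec prelim} fixes the notation and states the results that we quote. Theorem \ref{thm entropy} is proved in Section \ref{sec convex}. The barrier is constructed in Section \ref{sec barrier}, and Section \ref{sec estimates} contains the estimates on the set where it is bounded. Theorem \ref{thm main} and its corollaries are proved in Section \ref{sec compact}.

\section{Preliminaries}\label{sec prelim}

\subsection{Conventions}
We take $d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$, so that $dd^c=\sqrt{-1}\partial\bar\partial$. We write $\tr_u=\tr_{\om_u}$, $\Delta_u=\tr_udd^c$, $\Delta=\tr_\om dd^c$ and $F=F_u$. Thus $\Delta_uf\le0$ at a maximum of $f$, and $\Delta_uu=n-\tr_u\om$.

Put $L=\Lambda+B$, with $B$ as in Theorem \ref{thm entropy}. Since $\Delta_uF=\tr_u\Ric(\om)-R(\om_u)$, we have
\begin{align}
\Delta_uF&\ge-L(1+\tr_u\om)&&\text{for }u\in\cH_\Lambda^+,\label{one side}\\
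|\Delta_uF|&\le L(1+\tr_u\om)&&\text{for }u\in\cH_\Lambda.\label{two sides}
\end{align}
The Lelong number of a quasi-plurisubharmonic (quasi-psh) function is normalised by $\nu(\log|z|,0)=1$. Constants denoted by $C$ never depend on $u$.

\subsection{Pluripotential theory}\label{subsec facts}
We use the following results.
\begin{enumerate}
\item[(P1)] The $\om$-psh functions $\psi$ with $\sup\psi=0$ form a compact subset of $L^1$. There is $\alpha_0>0$ such that $\int_Xe^{-\alpha_0\psi}\om^n\le C$ for all of them \cite{T}.
\item[(P2)] For smooth $f>0$ with $\int_Xf\om^n=1$, there is $v\in\cH$ with $\om_v^n=f\om^n$ \cite{Y}. The norm $\|v\|_{L^\infty}$ is bounded in terms of $\|f\|_{L^2}$ \cite{Ko}.
\item[(P3)] If $\psi$ is quasi-psh and $c>0$, then $E_c(\psi)=\{x:\nu(\psi,x)\ge c\}$ is a proper analytic subset \cite{Si}.
\item[(P4)] If $\Phi(x,w)$ is psh on the product of a ball and a half-plane $\{\re w<a\}$, and is independent of $\operatorname{Im}w$, then $\inf_w\Phi(x,w)$ is psh or identically $-\infty$ \cite{Ki1}.
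\item[(P5)] For any $\eps>0$, a continuous $A\om$-psh function is a uniform limit of smooth $(A+\eps)\om$-psh functions \cite{Ri}.
\end{enumerate}

In Section \ref{sec compact}, the background form runs through a sequence of K\"ahler forms converging smoothly to $\om$. The constants of Sections \ref{sec convex}--\ref{sec estimates} depend on the background only through (P1), (P2), and bounds on its local potentials and curvature. Hence they are uniform along such a sequence.

\subsection{The geodesic equation}\label{subsec geodesic}
Let $\Sigma=(0,1)\times\mathbb R/\mathbb Z$, with complex coordinate $w=t+\sqrt{-1}s$, and let $\pi:X\times\Sigma\to X$ be the projection. Fix $u\in\cH$. By \cite{C2,CTW}, there is a geodesic $u_t$ with $u_0=u$ and $u_1=0$. The function $U(x,w)=u_t(x)$ is of class $C^{1,1}$ up to the boundary, and
\[
\Omega=\pi^*\om+dd^cU\ge0,\qquad\Omega^{n+1}=0\quad\text{almost everywhere}.
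\]
It is the largest subsolution with these boundary values. The constant path $u$ is a subsolution, so $u_t\ge u$. As $u_t$ is convex in $t$, we get
\begin{equation}\label{velocity}
0\le\dot u_0\le\dot u_t,\qquad\dot u_0\le-u,\qquad u_t-u\le t\dot u_t.
\end{equation}
The densities $\varrho_t=\om_{u_t}^n/\om^n$ are bounded uniformly in $t$, and the currents $\om_{u_t}^p$ are weakly continuous in $t$. The $K$-energy is continuous on $[0,1]$ along $u_t$ by \cite{BB}, and so are its two energy terms. Therefore
\begin{equation}\label{entropy continuous}
t\mapsto\int_X\varrho_t\log\varrho_t\,\om^n\quad\text{is continuous on }[0,1].
\end{equation}

\subsection{Bergman kernels}
Let $\phi$ be psh on a neighbourhood of the closure of a ball $\mathbb B\subset\mathbb C^n$. Let $K_{\ell\phi}$ be the Bergman kernel, on the diagonal, of the holomorphic functions in $L^2(\mathbb B,e^{-\ell\phi})$.
\begin{enumerate}
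\item[(B1)] If $\phi=\phi_w(x)$ is bounded and jointly psh in $(x,w)$, then $\log K_{\ell\phi_w}(x)$ is jointly psh \cite{Be1}.
\item[(B2)] If $\phi$ has bounded Laplacian, then $(\pi/\ell)^nK_{\ell\phi}e^{-\ell\phi}\to\det(\phi_{i\bar j})$ in $L^1_{loc}(\mathbb B)$ as $\ell\to\infty$. On compact subsets, these functions are bounded in terms of the bound on the Laplacian \cite[Theorem 2.1]{BB}.
\end{enumerate}

\section{Convexity of the localised entropy}\label{sec convex}
We keep the notation of Section \ref{subsec geodesic}. Fix a smooth function $\chi:\mathbb R\to[0,1]$, and put $\Theta(y)=\int_0^y\chi$. Define
\[
\cM_\chi(t)=\int_X\chi(\dot u_t)\,(\log\varrho_t-Lu_t)\,\om_{u_t}^n.
\]
Note that $\cM_\chi(1)=0$. The goal of this section is the following proposition, from which we deduce Theorem \ref{thm entropy}.

\begin{prop}\label{prop convex}
For almost every $t\in(0,1)$, we have $\cM_\chi(t)\le(1-t)\cM_\chi(0)$.
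\end{prop}

\subsection{Cut-off functions}
\begin{lem}\label{lem closed}
The positive current $\Gamma=\chi(\dot U)\,\Omega^n$ on $X\times\Sigma$ is closed. Moreover, for every $h\in C^\infty(X)$ and $t\in[0,1]$,
\begin{equation}\label{transport}
\frac d{dt}\int_Xh\,\chi(\dot u_t)\,\om_{u_t}^n=n\int_X\Theta(\dot u_t)\,dd^ch\wedge\om_{u_t}^{n-1}.
\end{equation}
\end{lem}
\begin{proof}
As $U$ does not depend on $s$, almost everywhere we have
\begin{equation}\label{Omega}
\Omega=\om_{u_t}+dt\wedge d_X^c\dot u_t+\tfrac12\,d\dot U\wedge ds.
\end{equation}
Contracting $\Omega^{n+1}=0$ with $\partial_s$ gives $d\dot U\wedge\Omega^n=0$ almost everywhere. The form $\Omega^n$ is closed with bounded coefficients, and $\chi(\dot U)$ is Lipschitz. So the Leibniz rule applies, and $d\Gamma=\chi'(\dot U)\,d\dot U\wedge\Omega^n=0$.

For $\xi\in C_c^\infty(0,1)$, we pair $\Gamma$ with the exact form $d(\xi(t)h\,ds)$. By \eqref{Omega}, this gives
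\[
\int_0^1\xi'\int_Xh\,\chi(\dot u_t)\,\om_{u_t}^n\,dt=n\int_0^1\xi\int_Xdh\wedge d^c\Theta(\dot u_t)\wedge\om_{u_t}^{n-1}\,dt.
\]
Integration by parts on $X$ yields \eqref{transport} in the sense of distributions. Both integrals in \eqref{transport} are continuous on $[0,1]$, so the identity holds at every $t$.
\end{proof}

\subsection{Subharmonicity}
\begin{lem}\label{lem subharmonic}
We have $\cM_\chi''\ge0$ on $(0,1)$ in the sense of distributions.
\end{lem}
\begin{proof}
Put $G=\log\varrho_t-LU$ and $G_A=\max(G,-A)$. We claim that
\begin{equation}\label{positive}
dd^c(G_A\Gamma)\ge0\quad\text{on }X\times\Sigma.
\end{equation}
This is a local statement. Take a coordinate ball $\mathbb B$ with $\om=dd^c\gamma$ near its closure, and put $\phi=\gamma+U$. Since $\Gamma$ is closed and positive, $dd^c(v\Gamma)\ge0$ for each locally bounded psh function $v$. Also, $dd^c(\phi\Gamma)=\chi(\dot U)\Omega^{n+1}=0$.

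Define
\[
v_\ell=\log\big((\pi/\ell)^nK_{\ell\phi_w}\big)-\log\det(\gamma_{i\bar j})+L\gamma,\qquad G^\ell=v_\ell-(\ell+L)\phi.
\]
The function $v_\ell$ is psh, by (B1) and the inequality $\Ric(\om)+L\om\ge0$. Hence
\[
\max(G^\ell,-A)=\max\big(v_\ell,(\ell+L)\phi-A\big)-(\ell+L)\phi
\]
satisfies $dd^c\big(\max(G^\ell,-A)\Gamma\big)\ge0$. By (B2) and dominated convergence in $t$, we have $e^{G^\ell}\to e^G$ in $L^1_{loc}(\mathbb B\times\Sigma)$. The map $y\mapsto\max(\log y,-A)$ is Lipschitz, so $\max(G^\ell,-A)\to G_A$ in $L^1_{loc}$. As $\Gamma$ has bounded coefficients, \eqref{positive} follows.

Testing \eqref{positive} against nonnegative functions of $t$, we see that
\[
t\mapsto\int_X\chi(\dot u_t)\,G_A\,\om_{u_t}^n
\]
has nonnegative second derivative. These functions converge boundedly to $\cM_\chi$ as $A\to\infty$, because $\varrho_t\log\varrho_t$ is bounded.
\end{proof}

\subsection{Continuity at the endpoints}
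\begin{lem}\label{lem endpoints}
The function $\cM_\chi$ is continuous at $t=0$ and at $t=1$.
\end{lem}
\begin{proof}
Let $a\in\{0,1\}$. Then $\log\varrho_a$ is smooth. By \eqref{entropy continuous} and the weak continuity of $\om_{u_t}^n$,
\[
\int_X\log\frac{\varrho_t}{\varrho_a}\,\om_{u_t}^n\to0\quad\text{as }t\to a.
\]
Pinsker's inequality gives $\varrho_t\to\varrho_a$ in $L^1$. The densities are uniformly bounded, so $\varrho_t\log\varrho_t\to\varrho_a\log\varrho_a$ in $L^1$ as well. Finally, $u_t$ and $\dot u_t$ converge uniformly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop convex}]
By Lemma \ref{lem subharmonic}, $\cM_\chi$ agrees almost everywhere with a convex function. By Lemma \ref{lem endpoints}, this function has boundary limits $\cM_\chi(0)$ and $\cM_\chi(1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm entropy}}
Fix $k'>k$. Choose $\chi$ nonincreasing, equal to $1$ on $(-\infty,k]$ and to $0$ on $[k',\infty)$. For $y\ge0$, we have $0\le y\chi(y)\le\Theta(y)\le k'$. Since $\log\varrho_0=F$, we can write
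\begin{align*}
\cM_\chi(t)&=\int_X\chi(\dot u_t)\log\frac{\varrho_t}{\varrho_0}\,\om_{u_t}^n+\int_X\chi(\dot u_t)(F-Lu)\,\om_{u_t}^n\\
&\quad-L\int_X\chi(\dot u_t)(u_t-u)\,\om_{u_t}^n\\
&=I+II+III.
\end{align*}

For the first term, we use $\varrho_t\log(\varrho_t/\varrho_0)\ge\varrho_t-\varrho_0$, and then \eqref{transport} with $h=1$:
\[
I\ge\int_X\chi(\dot u_t)(\om_{u_t}^n-\om_u^n)=\int_X\big(\chi(\dot u_0)-\chi(\dot u_t)\big)\om_u^n\ge0.
\]
The last inequality holds because $\chi$ is nonincreasing and $\dot u_0\le\dot u_t$.

For the second term, \eqref{one side} gives $\Delta_u(F-Lu)\ge-(n+1)L$. Taking $h=F-Lu$ in \eqref{transport}, we obtain
\begin{align*}
II&=\cM_\chi(0)+t\int_X\Theta(\dot u_0)\,\Delta_u(F-Lu)\,\om_u^n+o(t)\\
&\ge\cM_\chi(0)-(n+1)Lk't+o(t).
\end{align*}
By \eqref{velocity}, we have $III\ge-Lk't$.

We insert these bounds into Proposition \ref{prop convex}, divide by $t$, and let $t\to0$ outside a null set. The result is
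\[
\cM_\chi(0)\le(n+2)Lk'.
\]
On the other hand, $u\le0$ and $Fe^F\ge-e^{-1}$. By \eqref{velocity}, $\chi(\dot u_0)=1$ on $\{u\ge-k\}$. Hence
\[
\cM_\chi(0)\ge\int_{\{u\ge-k\}}\max(F,0)\,\om_u^n-e^{-1}.
\]
Letting $k'\to k$ proves the theorem. \qed

\medskip
Put $C_1=1+(n+2)L$. We will use the theorem in the following form: for $u\in\cH^+_\Lambda$, $k\ge1$ and $\tau>0$,
\begin{equation}\label{chebyshev}
\om_u^n\big(\{u\ge-k,\ F>\tau\}\big)\le C_1k/\tau.
\end{equation}

\section{Upper bound of the volume form}\label{sec barrier}

\subsection{The barrier}
In the next proposition, the linear dependence on $k$ is needed for the case of total concentration.

\begin{prop}\label{prop barrier}
Let $m,a,b\in(0,1)$ and $\lambda>0$ satisfy
\begin{equation}\label{parameters}
1-m<a,\qquad\lambda(1-b)\ge L,\qquad n\lambda\,(ba^{-1/n}-1)>L.
\end{equation}
There is $C=C(n,L,m,a,\lambda)$ with the following property. If $u\in\cH_\Lambda^+$, $k\ge1$ and $\om_u^n(\{u\ge-k\})\ge m$, then there is $\psi\in\cH$ such that
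\[
F\le Ck+\lambda(u-b\psi)\quad\text{on }X.
\]
\end{prop}

For any $m\in(0,1)$, we can satisfy \eqref{parameters} by choosing $a\in(1-m,1)$, then $b\in(a^{1/n},1)$, and then $\lambda$ large.

\begin{proof}
Define $\eta>0$ by $a=1-m+2\eta$, and put
\[
S_0=\{u\ge-k,\ F\le C_1k/\eta\},\qquad S=\{u>-2k,\ F<2C_1k/\eta\}.
\]
Then $S$ is an open neighbourhood of the compact set $S_0$. By \eqref{chebyshev}, $\om_u^n(S_0)\ge m-\eta$. Choose a smooth function $0<h\le1$ with $h\le\eta$ on $S_0$ and $h=1$ outside $S$. Then $a'=\int_Xh\,\om_u^n\le a$. By (P2), there is $\psi\in\cH$ with
\[
\om_\psi^n=\frac h{a'}\,\om_u^n.
\]
Outside $S$, the inequality of arithmetic and geometric means gives $\tr_u\om_\psi\ge na^{-1/n}$.

Consider $H=F+\lambda(b\psi-u)$. By \eqref{one side},
\[
\Delta_uH\ge-L+\big(\lambda(1-b)-L\big)\tr_u\om+\lambda(b\tr_u\om_\psi-n).
\]
By \eqref{parameters}, the right-hand side is positive outside $S$. So $H$ attains its maximum in $S$, where $H\le(2C_1/\eta+2\lambda)k$.
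\end{proof}

\subsection{Attenuation of the barrier}
A limit of barriers can have poles on a dense set. We remove the weak poles by Kiselman's attenuation \cite{Ki2}, following Demailly \cite{De}. The gluing below is the one of \cite{BK}, and the volume estimate follows an idea from \cite{DDG}. We include the proof because we need constants which do not depend on $\|\psi\|_{L^\infty}$.

\begin{lem}\label{lem attenuation}
Given $\eps,q>0$, there are $c,C>0$ and an assignment $\psi\mapsto\hat\psi$ from $\cH$ to $C^\infty(X)$ such that:
\begin{enumerate}
\item $\hat\psi\le0$ and $dd^c\hat\psi\ge-(1+\eps)\om$;
\item $\int_Xe^{q(\hat\psi-\psi)}\om^n\le C$;
\item if $\psi_j\in\cH$ converge in $L^1$ to an $\om$-psh function $\psi_\infty$, then the functions $\hat\psi_j$ are locally uniformly bounded on $X\setminus E_c(\psi_\infty)$.
\end{enumerate}
In the situation of (3), it follows that $\sup_j\int_Ke^{-q\psi_j}\om^n<\infty$ for every compact set $K\subset X\setminus E_c(\psi_\infty)$.
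\end{lem}

\begin{proof}
\textbf{Step 1: construction.} Choose finitely many coordinate balls $\mathbb B_\alpha(4)$ of radius $4$ such that the concentric balls $\mathbb B_\alpha(1)$ cover $X$. Let $\gamma_\alpha\le0$ be a potential of $\om$ which is smooth up to the boundary, and put $\phi_\alpha=\gamma_\alpha+\psi\le0$. Let $c\le1/4$ be small. For $x\in\overline{\mathbb B_\alpha(2)}$ and $0<t\le c$, define
\[
M_\alpha(x,t)=\sup_{|y-x|\le t}\phi_\alpha(y),\qquad
\psi_\alpha(x)=\inf_{0<t\le c}\Big(M_\alpha(x,t)+c\log\frac ct\Big)-\gamma_\alpha(x).
\]
The function $M_\alpha(x,e^{\re w})=\sup_{|\zeta|\le1}\phi_\alpha(x+e^w\zeta)$ is psh in $(x,w)$. So $M_\alpha$ is convex in $\log t$, and $\psi_\alpha$ is $\om$-psh by (P4). It is Lipschitz, since $\phi_\alpha$ is.

There is $D\ge1$ such that, at points of $\overline{\mathbb B_\alpha(2)}\cap\overline{\mathbb B_\beta(2)}$ and for small $t$, the ball of radius $t/D$ in the chart $\alpha$ lies in the ball of radius $t$ in the chart $\beta$. Hence
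\[
M_\alpha(x,t/D)-\gamma_\alpha(x)\le M_\beta(x,t)-\gamma_\beta(x)+Ct.
\]
It follows that $|\psi_\alpha-\psi_\beta|\le C_0c$ on the overlap, with $C_0$ independent of $c$ and $\psi$.

Fix smooth functions $-1\le\zeta_\alpha\le0$, equal to $0$ on $\mathbb B_\alpha(1)$ and to $-1$ near $\partial\mathbb B_\alpha(2)$. Set
\[
\tilde\psi(x)=\max_{\alpha:\,x\in\mathbb B_\alpha(2)}\big(\psi_\alpha(x)+2C_0c\,\zeta_\alpha(x)\big).
\]
The term with index $\alpha$ does not realise the maximum near $\partial\mathbb B_\alpha(2)$. Thus $\tilde\psi$ is continuous and $(1+Cc)\om$-psh. Taking $t=c$ shows that $\tilde\psi\le Cc$. We fix $c$ with $Cc\le\min(1,\eps/2)$ and $c\le1/(4q)$. By (P5), there is a smooth $\hat\psi$ satisfying (1) and $\tilde\psi-3\le\hat\psi\le\tilde\psi-1$.

\smallskip
\noindent\textbf{Step 2: integrability.} We drop the index $\alpha$ from $\phi$, $M$ and $\mathbb B$. Let $A_r\phi(x)$ be the average of $\phi$ over the ball of radius $r=\sqrt t$ about $x$. If $|y-x|\le t$, this ball lies in the ball of radius $r+t$ about $y$. Since $\phi\le0$, the mean value inequality gives
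\[
M(x,t)\le(1+r)^{-2n}A_r\phi(x)\le A_r\phi(x)+2nr\,|A_r\phi(x)|.
\]
Choose $\xi\in C_c^\infty(\mathbb B(3))$ with $\xi\ge0$ and $\xi=1$ on $\mathbb B(2)$. As $A_r\phi\ge\phi$,
\[
\int_{\mathbb B(2)}(A_r\phi-\phi)\le\int\xi\,(A_r\phi-\phi)=\int\phi\,(A_r\xi-\xi)\le Cr\|\phi\|_{L^1(\mathbb B(4))}.
\]
By (P1), we conclude that $\int_{\mathbb B(2)}(M(\cdot,t)-\phi)\le C\sqrt t$.

For $\tau\ge0$, take $t=ce^{-\tau/c}$. Then $\psi_\alpha-\psi\le M(\cdot,t)-\phi+\tau$. Therefore the set $\{\psi_\alpha-\psi>1+\tau\}\subset\mathbb B(2)$ has volume at most $Ce^{-\tau/(2c)}\le Ce^{-2q\tau}$. This proves (2).

\smallskip
\noindent\textbf{Step 3: lower bound.} Let $x_0\in\mathbb B_\alpha(1)$ with $\nu(\psi_\infty,x_0)<c$. For some small $t_1<c$,
\[
\sup_{|y-x_0|<t_1/2}(\gamma_\alpha+\psi_\infty)(y)>-c\log(c/t_1).
\]
For a psh function on an open ball, the supremum equals the essential supremum. So the same inequality holds for $\psi_j$ when $j$ is large. For these $j$, and for $|x-x_0|<t_1/2$, the function $M$ associated with $\psi_j$ satisfies
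\[
-c\log(c/t_1)<M(x,t_1)\le M(x,c)\le0.
\]
By convexity, the slope of $M(x,\cdot)$ in $\log t$ is at most $c$ on $(0,t_1]$. Thus $M(x,t)+c\log(c/t)\ge M(x,t_1)$ for $t\le t_1$. For $t\ge t_1$, the same holds by monotonicity. Hence $\hat\psi_j\ge-c\log(c/t_1)-3$ near $x_0$, which proves (3).
\end{proof}

\section{Estimates away from the poles}\label{sec estimates}
This section is devoted to the following proposition.

\begin{prop}\label{prop estimates}
Let $u\in\cH_\Lambda$, and let $\delta,\lambda,N>0$. Suppose that there are smooth functions $\rho\le0$ and $g\ge1$ on $X$ such that
\[
\om+dd^c\rho\ge2\delta\om,\qquad\|g\|_{L^4(\om^n)}\le N,\qquad e^F\le g\,e^{\lambda(u-\rho)}.
\]
If $\rho\ge-M$ on an open set $W$, then for each compact $K\subset W$ and each $\alpha<1$,
\[
\|u\|_{C^{3,\alpha}(K)}\le C,\qquad\om_u\ge C^{-1}\om\quad\text{on }K.
\]
Here $C$ depends only on $(X,\om)$, $\Lambda$, $\delta$, $\lambda$, $N$, $M$, $K$, $W$ and $\alpha$.
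\end{prop}

\subsection{The volume ratio}
\begin{lem}\label{lem F}
There are constants $A,C$ and a smooth function $y\ge0$ such that $|y-(u-\rho)|\le C$ and
\begin{equation}\label{y}
\Delta_uy\le n-\delta\tr_u\om,\qquad\Delta y\le\tr_\om\om_u,\qquad|F|\le Ay+C.
\end{equation}
\end{lem}
\begin{proof}
Let $v\in\cH$ solve $\om_v^n=\kappa g^2\om^n$, where the normalising constant satisfies $N^{-2}\le\kappa\le1$. By (P2), $|v|\le C$. Put $y=u-\rho-\delta v$. Then
\begin{equation}\label{hessian y}
dd^cy\le\om_u-\delta\om-\delta\om_v,\qquad e^F\le g\,e^{\lambda y}.
\end{equation}
At a minimum of $y$, we have $\om_u\ge\delta\om_v$. So $\delta^n\kappa g^2\le e^F\le ge^{\lambda y}$ at this point, and hence $y\ge-C$ on $X$. We add a nonnegative constant to $y$ so that $y\ge0$. This preserves \eqref{hessian y}, which implies the first two inequalities in \eqref{y}.

Let $A=\max(2\lambda,(L+1)/\delta)$. At a maximum of $F-Ay$, \eqref{two sides} and \eqref{hessian y} give
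\[
L+An\ge A\delta\tr_u\om_v\ge A\delta n\,(\kappa g^2e^{-F})^{1/n}.
\]
So $g\le Ce^{F/2}$ at this point. By \eqref{hessian y}, $F\le2\lambda y+C\le Ay+C$ there, and therefore $F-Ay\le C$ on $X$.

At a minimum of $F+Ay$, we get $\tr_u\om\le L+An$ in the same way. This implies $F\ge-C$ at that point. Since $y\ge0$, we conclude that $F+Ay\ge-C$ on $X$.
\end{proof}

In particular, $u$, $y$ and $F$ are bounded on $W$.

\subsection{The integral Laplacian estimate}
The next two lemmas adapt computations of Chen and Cheng \cite{CC1}.

\begin{lem}\label{lem Lp}
For every integer $p\ge1$, the functions $\tr_\om\om_u$ and $\tr_u\om$ are bounded in $L^p(W,\om^n)$.
\end{lem}
\begin{proof}
For $n=1$, this follows from Lemma \ref{lem F}. Assume $n\ge2$, and put $Q=\tr_\om\om_u$. The Aubin--Yau inequality \cite{Y} reads
\[
\Delta_u\log Q\ge\frac{\Delta F}Q-B'\tr_u\om,
\]
where $B'$ depends only on the curvature of $\om$. Fix $D\ge A$ with $D\delta\ge L+B'+1$, and define
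\[
f=e^{-(p+1)(F+Dy)}Q,\qquad P=pF+(p+1)Dy.
\]
Then $e^{-P}Q\,\om^n=f\,\om_u^n$, and $P\ge-C_p$ by \eqref{y}. From \eqref{two sides} and \eqref{y},
\[
\Delta_u\log f\ge\frac{\Delta F}Q+\tr_u\om-C_p.
\]
Since $\int_X\Delta_u(f^p)\,\om_u^n=0$, it follows that
\begin{equation}\label{integrated}
\int_Xf^p\big(p|\partial\log f|_u^2+\tr_u\om\big)\om_u^n+\int_Xf^{p-1}e^{-P}\Delta F\,\om^n\le C_p\int_Xf^p\om_u^n.
\end{equation}

By \eqref{y}, we have $\Delta F\ge\frac1p\Delta P-2DQ$. Integrating by parts and using $|\cdot|^2_\om\le Q|\cdot|_u^2$, we find
\begin{align*}
\int_Xf^{p-1}e^{-P}\Delta P\,\om^n
&=\int_Xf^{p-1}e^{-P}\big(|\partial P|_\om^2-(p-1)\re\langle\partial\log f,\partial P\rangle_\om\big)\om^n\\
&\ge-\frac{p^2}4\int_Xf^p|\partial\log f|_u^2\,\om_u^n.
\end{align*}
So \eqref{integrated} implies $\int_Xf^p\tr_u\om\,\om_u^n\le C_p\int_Xf^p\om_u^n$. Moreover,
\[
(\tr_u\om)^{n-1}\ge e^{-F}Q=fe^P\ge C_p^{-1}f.
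\]
Hence $\int_Xf^{p+1/(n-1)}\om_u^n\le C_p\int_Xf^p\om_u^n$, and H\"older's inequality gives $\int_Xf^p\om_u^n\le C_p$. As $F$ and $y$ are bounded on $W$, this bounds $Q$ in $L^p(W)$. Finally, $\tr_u\om\le e^{-F}Q^{n-1}$.
\end{proof}

\subsection{The local estimate}
Fix a coordinate ball $\mathbb B_1\Subset W$, on which $\om_u=dd^c\phi$ with $\phi$ uniformly bounded. Put
\[
G=\log\det(\phi_{i\bar j}),\quad h=\Delta_uG=-R(\om_u),\quad Q_0=\sum_i\phi_{i\bar i},\quad T=1+Q_0+\sum_i\phi^{i\bar i}.
\]
We know that $G$ is bounded, that $|h|\le CT$, and that $T$ is bounded in $L^p(\mathbb B_1)$ for each $p<\infty$. In particular, $\om_u^n$ is comparable with Lebesgue measure.

\begin{lem}\label{lem local}
The function $z=e^{G/2}|\partial G|_u^2+Q_0+1$ satisfies $z\le C$ on $\mathbb B_{1/2}$.
\end{lem}
\begin{proof}
We have $\Ric(\om_u)=-dd^cG$. In a unitary frame for $\om_u$, with covariant derivatives, Bochner's formula gives
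\begin{align*}
e^{-G/2}\Delta_u\big(e^{G/2}|\partial G|_u^2\big)
&=\sum_{i,j}\big|G_{ij}+\tfrac12G_iG_j\big|^2+|dd^cG|_u^2\\
&\quad+\tfrac12h|\partial G|_u^2+2\re\langle\partial h,\partial G\rangle_u.
\end{align*}
Indeed, the Ricci term $-G_{i\bar j}G_{\bar i}G_j$ cancels with a cross term coming from the factor $e^{G/2}$. Concavity of $\log\det$ gives
\[
\Delta_uQ_0\ge-Q_0|dd^cG|_u\ge-e^{G/2}|dd^cG|_u^2-CQ_0^2.
\]
Adding the two, we obtain
\[
\Delta_uz\ge2e^{G/2}\re\langle\partial h,\partial G\rangle_u-CTz.
\]

Let $p\ge2$ and $\eta\in C_c^\infty(\mathbb B_1)$ with $\eta\ge0$. We multiply by $\eta^2z^{p-1}$ and integrate against $\om_u^n$. After an integration by parts, the term containing $\partial h$ is bounded in absolute value by
\[
C\int|h|\Big(\eta^2z^{p-1}(|h|+z)+p\,\eta^2z^{p-3/2}|\partial z|_u+\eta|\partial\eta|_u\,z^{p-1/2}\Big).
\]
Write $|\cdot|_0$ for the Euclidean norm, so that $T^{-1}|\cdot|_0^2\le|\cdot|_u^2\le T|\cdot|_0^2$. Using $z\ge1$ and Young's inequality, we arrive at
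\begin{equation}\label{caccioppoli}
\int|\partial(\eta z^{p/2})|_u^2\le Cp^2\int(\eta^2+|\partial\eta|_0^2)\,T^2z^p.
\end{equation}

Fix $r\in(2n/(n+1),2)$. Its Sobolev exponent is $r^*=2nr/(2n-r)>2$. Fix also $\sigma\in(1,r^*/2)$. By H\"older's inequality and the integrability of $T$, the left-hand side of \eqref{caccioppoli} controls $\|\partial(\eta z^{p/2})\|_{L^r}^2$. Sobolev's inequality then gives, for $0<r_1<r_2<1$,
\[
\|z\|_{L^{pr^*/2}(\mathbb B_{r_1})}\le\Big(\frac{Cp^2}{(r_2-r_1)^2}\Big)^{1/p}\|z\|_{L^{p\sigma}(\mathbb B_{r_2})}.
\]
Moser iteration, followed by the usual interpolation to lower the exponent, yields $\sup_{\mathbb B_{1/2}}z\le C\|z\|_{L^1(\mathbb B_{3/4})}$. To bound the last norm, we test $\Delta_uG=h$ against $\eta^2G$:
\[
\int\eta^2|\partial G|_u^2\le C\int(\eta^2+|\partial\eta|_0^2)\,T\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop estimates}]
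By Lemma \ref{lem local} and the bound on $G$, the matrix $(\phi_{i\bar j})$ is bounded above and below on $\mathbb B_{1/2}$, and $G$ is uniformly Lipschitz there. A bounded psh function with bounded Laplacian and positive H\"older continuous Monge--Amp\`ere density satisfies an interior $C^{2,\beta}$ estimate for some $\beta>0$ \cite{W}. We apply this to $\phi$.

Now $h$ is bounded, so the equation $\Delta_uG=h$ bounds $G$ in $W^{2,p}_{loc}$ for every $p<\infty$. Thus $G$ is bounded in $C^{1,\alpha}_{loc}$. We differentiate $\log\det(\phi_{i\bar j})=G$ once and apply the Schauder estimates twice. This bounds $\phi$ in $C^{3,\alpha}_{loc}$. Covering $K$ by finitely many balls completes the proof.
\end{proof}

\section{Concentration and compactness}\label{sec compact}

\subsection{Proof of Theorem \ref{thm main}}
After multiplying $\om_j$ by constants which tend to $1$, we may assume that $\int_X\om_j^n=1$. Adding harmonic forms to $\om$, we get K\"ahler forms $\om^{(j)}\in[\om_j]$ for large $j$, converging smoothly to $\om$. Write
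\[
\om_j=\om^{(j)}+dd^cu_j,\qquad\sup u_j=0,\qquad\om_j^n=e^{F_j}(\om^{(j)})^n.
\]
We apply the preceding sections with background $\om^{(j)}$, and with $2\Lambda$ in place of $\Lambda$. As noted in Section \ref{subsec facts}, all constants, including $L$ and $\alpha_0$, can be taken independent of $j$. In Lemma \ref{lem attenuation} we use local potentials of $\om^{(j)}$ which converge smoothly, and its proof is unchanged.

Pass to a subsequence so that $\om_j^n\to\mu$, so that $u_j\to u_\infty$ in $L^1$, and so that
\[
V_k=\lim_{j\to\infty}\om_j^n(\{u_j\ge-k\})
\]
exists for every integer $k\ge1$. Let $V_\infty=\sup_kV_k$. Choose $\eps_0>0$ so small that $b_0=2(2\eps_0)^{1/n}$ satisfies $b_0\le1/2$ and $8Lb_0\le\alpha_0$. We distinguish three cases according to the value of $V_\infty$. Passing to a further subsequence changes neither $\mu$ nor $V_\infty$.

\subsubsection{Compactness}
Suppose that $V_\infty>1-\eps_0$. The parameters
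\[
m=1-\eps_0,\qquad a=2\eps_0,\qquad b=b_0,\qquad\lambda=2L
\]
satisfy \eqref{parameters}. Apply Proposition \ref{prop barrier} with a fixed $k$ such that $V_k>m$. For large $j$, it gives
\[
e^{F_j}\le g_je^{2Lu_j},\qquad g_j=Ce^{-2Lb_0\psi_j}\ge1.
\]
By (P1), the functions $g_j$ are bounded in $L^4$. Proposition \ref{prop estimates}, with $\rho=0$ and $W=X$, shows that (1) holds along a subsequence.

\subsubsection{Partial concentration}
Suppose that $0<V_\infty\le1-\eps_0$. Fix $k$ and $m$ with $0<m<V_k$, and choose $a,b,\lambda$ satisfying \eqref{parameters}. For large $j$, Proposition \ref{prop barrier} gives
\[
F_j\le C+\lambda(u_j-b\psi_j).
\]
We may assume that $\psi_j\to\psi_\infty$ in $L^1$. Apply Lemma \ref{lem attenuation} with $q=4\lambda b$, and with $\eps$ so small that $2\delta=1-b(1+\eps)$ is positive. Put
\[
\rho_j=b\hat\psi_j,\qquad g_j=1+e^{C+\lambda b(\hat\psi_j-\psi_j)},\qquad Z=E_c(\psi_\infty).
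\]
Then $\rho_j$ and $g_j$ satisfy the hypotheses of Proposition \ref{prop estimates} uniformly in $j$. The set $Z$ is a proper analytic subset by (P3), and the $\rho_j$ are locally uniformly bounded on $X\setminus Z$. By a diagonal argument, a subsequence of $\om_j$ converges in $C^{1,\alpha}_{loc}(X\setminus Z)$ to a K\"ahler metric. In particular, $\mu(Z)<1$.

The $u_j$ are uniformly bounded on each open set $W\Subset X\setminus Z$. Hence $\mu(W)\le\liminf\om_j^n(W)\le V_\infty$. It follows that $\mu(Z)\ge1-V_\infty\ge\eps_0$, so (2) holds.

\subsubsection{Total concentration}
Suppose that $V_\infty=0$. It is enough to find, for each $m\in(0,1)$, a proper analytic subset $Z_m$ such that
\begin{equation}\label{Zm}
\mu(X\setminus Z_m)\le2m.
\end{equation}
Define $k_j=\inf\{k:\om_j^n(\{u_j\ge-k\})\ge m\}$. Then $k_j\to\infty$, and
\begin{equation}\label{top}
\om_j^n(\{u_j>-k_j\})\le m\le\om_j^n(\{u_j\ge-k_j\}).
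\end{equation}
Apply Proposition \ref{prop barrier} with $k=k_j$. We get constants $C_m$ and $\lambda$, independent of $j$, and barriers $\psi_j\le0$ such that
\begin{equation}\label{deep barrier}
F_j\le C_mk_j+\lambda(u_j-\psi_j).
\end{equation}
We may assume that $\psi_j\to\psi_\infty$ in $L^1$. Set
\[
M=1+\frac{C_m+1}\lambda,\qquad A=\frac{C_1M}m,
\]
where $C_1$ is the constant in \eqref{chebyshev}. We use the last assertion of Lemma \ref{lem attenuation} twice, for $\psi_j$ with $q=\lambda$ and for $u_j$ with $q=2A$. This gives a proper analytic subset $Z_m=E_c(\psi_\infty)\cup E_{c'}(u_\infty)$ such that, for every open set $W\Subset X\setminus Z_m$,
\begin{equation}\label{integrable}
\int_W\big(e^{-\lambda\psi_j}+e^{-2Au_j}\big)(\om^{(j)})^n\le C_W.
\end{equation}

We estimate the volume of $W$ in three layers. The top layer $\{u_j>-k_j\}$ has volume at most $m$, by \eqref{top}.

Next, consider the middle layer $N_j=\{-Mk_j\le u_j\le-k_j\}$. By \eqref{chebyshev},
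\[
\om_j^n(N_j\cap\{F_j>Ak_j\})\le\frac{C_1Mk_j}{Ak_j}=m.
\]
On the rest of $N_j$, we have $F_j\le Ak_j\le-Ak_j-2Au_j$. So \eqref{integrable} gives
\[
\om_j^n(W\cap N_j\cap\{F_j\le Ak_j\})\le C_We^{-Ak_j}.
\]

On the bottom layer $\{u_j<-Mk_j\}$, the bound \eqref{deep barrier} implies $F_j\le-k_j-\lambda\psi_j$. By \eqref{integrable} again,
\[
\om_j^n(W\cap\{u_j<-Mk_j\})\le C_We^{-k_j}.
\]

Adding these estimates, we find $\mu(W)\le\liminf\om_j^n(W)\le2m$. This proves \eqref{Zm}. Hence $\mu$ is carried by $\bigcup_{\ell\ge2}Z_{1/\ell}$, and (3) holds.

Finally, the absolutely continuous part of $\mu$ has mass $1$ in case (1), mass strictly between $0$ and $1$ in case (2), and mass $0$ in case (3). So the alternatives exclude one another. \qed

\begin{rem}
The argument for total concentration uses only the upper bound on the scalar curvature.
\end{rem}

\subsection{Proof of the corollaries}
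\begin{lem}\label{lem big}
In Theorem \ref{thm main}, suppose also that $R(\om_j)\ge s_j\tr_{\om_j}\om-C$, where $s_j\to s$ and $2\pi c_1(K_X)+s[\om]$ is big. Then alternative (3) does not occur.
\end{lem}
\begin{proof}
By \cite{De}, there are $\eps>0$ and a quasi-psh function $\phi\le0$ with analytic singularities, smooth where it is finite, such that
\[
s\om-\Ric(\om)+dd^c\phi\ge2\eps\om.
\]
Let $F_j'=\log(\om_j^n/\om^n)$. The function $F_j'-\phi$ attains its minimum at a point where $\phi$ is finite. At this point, for large $j$,
\[
0\le\tr_{\om_j}\big(\Ric(\om)-dd^c\phi\big)-R(\om_j)\le C-\eps\tr_{\om_j}\om.
\]
So $F_j'\ge-C$ at this point, and therefore $F_j'\ge\phi-C$ on $X$. We conclude that $\mu\ge C^{-1}e^\phi\om^n$, which rules out (3).
\end{proof}

Corollary \ref{cor general type} follows from Theorem \ref{thm main} and Lemma \ref{lem big} with $s_j=0$, after a rescaling.

For Corollary \ref{cor path}, suppose that (1) or (2) holds. In local coordinates, the equation becomes
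\[
\log\det(\phi_{i\bar k})=G,\qquad\phi^{i\bar k}G_{i\bar k}=-c_j-s_j\tr_{dd^c\phi}\om.
\]
By the Schauder estimates, a $C^{l,\alpha}$ bound on $\phi$ with $l\ge3$ gives an interior $C^{l,\alpha}$ bound on $G$, and then an interior $C^{l+2,\alpha}$ bound on $\phi$. So the convergence is smooth, and the limit solves the equation with constants $c$ and $s$. By hypothesis, this excludes (1). In case (2), the volume of the limit is $1-\mu(Z)<1$. The last statement follows from Lemma \ref{lem big}. \qed

\begin{rem}\label{examples}
Constant sequences give (1). On $\mathbb P^1$, pulling back the round metric by diverging dilations gives (3). For (2), consider the metrics
\[
f_j(x)^{-1}dx^2+f_j(x)\,d\theta^2,\qquad0\le x\le1,
\]
where $f_j>0$ on $(0,1)$ and the metrics close up smoothly at both ends. Their Gauss curvature is $-f_j''/2$. Let $f_j$ converge smoothly to a function $f\ge0$ whose only interior zero is $x=1/2$. Identify each surface with $\mathbb P^1$ by $\log|z|=\int_{1/4}^xdx/f_j$. Then the metrics converge smoothly on $\mathbb C$, and half of the area concentrates at infinity. Taking products with a fixed K\"ahler manifold gives examples in every dimension.
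\end{rem}

\end{document}
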